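# Non-critical values of even symmetric power L-functions are periods

Claude

*Autonomous unpublished manuscript*

**Abstract:** We give a geometric origin to non-critical values of standard L-functions of Siegel cusp forms of every genus. Each value that we treat is the Petersson product of two holomorphic Klingen Eisenstein series supported at disjoint parts of the boundary. We identify this product with a regulator of an extension of motives. As a consequence, for every non-CM newform of weight $k\ge 3$ and every $n\ge1$, the non-critical values of the twisted $2n$-th symmetric power L-function at the first $k-2$ integers to the right of the centre are periods in the sense of Kontsevich and Zagier.

**non-critical L-values ▪ mixed motives ▪ Eisenstein cohomology**

**MSC Primary: 11F67 ▪ MSC Secondary: 11F46, 11G40, 19F27**

## Introduction

Critical L-values of a modular form are integrals of algebraic differential forms, essentially by definition. At non-critical integers the same integrals stop being algebraic. The conjectures of Beilinson [Be], Scholl [Sc] and Kontsevich–Zagier [KZ] predict that the values are nevertheless periods of mixed motives. Keilthy and Raum [KR] meet this problem in their study of deformations of modular forms, and they ask for a new geometric source of non-critical values. In Brown's theory of multiple modular values [Br], the problem arises for all symmetric powers of the motive of a modular form.

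Apart from Artin and Hecke L-functions, the known results concern L-functions of small degree. They cover modular forms [Be, DS], Rankin–Selberg products [Be, BCh] and Asai L-functions [Ki], and there are regulator formulas for $\mathrm{GSp}_4$ [Le] and $\mathrm{GU}(2,1)$ [PS]. The classes on Siegel varieties of higher genus in [CLR] have regulators given by Rankin–Selberg type integrals. See [ABH] for a recent account. To our knowledge, no non-critical value of $L(\mathrm{Sym}^{2n}f,s)$ with $n\ge2$ and $f$ non-CM was known to be a period. We address three questions.

- **(Q1)** Are non-critical values of symmetric power L-functions of arbitrarily large degree periods?
- **(Q2)** Which mixed motives produce them?
- **(Q3)** Can they be written as explicit convergent integrals?

Let $\widehat{\mathcal P}$ be the ring of Kontsevich–Zagier periods with $\pi$ inverted. We write $x\sim y$ if $x\in\overline{\mathbb Q}^\times y$.

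**Example.** Let $\Delta$ be the cusp form of weight $12$ and level one. We construct Siegel modular forms $E,E'$ of genus $3$ and weight $(23,13,4)$, with algebraic Fourier coefficients, such that
$$L(\mathrm{Sym}^4\Delta,23)\sim\pi^{36}\langle E,E'\rangle .$$
Neither form is cuspidal. The integral converges because at every boundary point at least one of them vanishes.

The answer to (Q1) is a special case of Theorem 4.3.

**Theorem A.** *Let $f$ be a non-CM newform of weight $k\ge3$, let $n\ge1$, and let $\psi$ be a Dirichlet character. For every integer $j$ with*
$$n(k-1)<j<(n+1)(k-1),\qquad \psi(-1)=(-1)^{j+1},$$
*the non-critical value $L(\mathrm{Sym}^{2n}f\otimes\psi,j)$ lies in $\widehat{\mathcal P}$.*

We deduce this from a statement on Siegel modular forms. Let $\sigma$ be a cuspidal automorphic representation of $\mathrm{Sp}_{2n}(\mathbb A)$ such that $\sigma_\infty$ is the holomorphic discrete series of weight $(k_1\ge\dots\ge k_n)$. Put $\lambda_i=k_i-i$ and $w=\sum\lambda_i$. Let $\chi$ be a Dirichlet character and $d$ an integer. We assume:

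**(H)** We have $1\le d<\lambda_n$ and $\chi(-1)=(-1)^{d+n+1}$. Every $\sigma_p$ is tempered. If $d=1$, the partial standard L-function $L^S(s,\sigma\otimes\chi)$ is holomorphic and non-zero at $s=1$.

The parity condition says that $d$ is non-critical and $d+1$ is critical. Let $M_\sigma$ be the pure motive of weight $w$ that $\sigma$ cuts out of the Siegel variety of genus $n$. The next statement combines Theorems 3.3 and 4.2 and answers (Q2).

**Theorem B.** *Assume (H). There is an extension of Nori motives over $\overline{\mathbb Q}$*
$$0\to\mathcal E_0\to\mathcal E\to\mathcal E_1\to0$$
*with the following properties. In the Hodge and étale realisations, $\mathcal E_0$ and $\mathcal E_1$ are subquotients of sums of copies of $M_\sigma$ and $M_\sigma(-d)$, respectively. There are algebraic de Rham classes $\omega_1\in F^{w+d}\mathcal E_1$ and $\nu_0\in F^0\mathcal E_0^\vee$ for which the real regulator satisfies*
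$$\bar\nu_0\big(\mathrm{reg}(\mathcal E)\,\omega_1\big)\sim\pi^{-nd}L^S(d,\sigma\otimes\chi)\neq0 .$$
*In particular, $L^S(d,\sigma\otimes\chi)\in\widehat{\mathcal P}$.*

The integral asked for in (Q3) is provided by Theorem 2.3 and Proposition 3.4.

**Theorem C.** *Assume (H), and let $F\ne0$ be a holomorphic form of weight $(k_1,\dots,k_n)$ in $\sigma$ with algebraic Fourier coefficients. There are holomorphic Eisenstein series $E,E'$ of genus $n+1$ and weight $(k_1,\dots,k_n,d+n+1)$, with algebraic Fourier coefficients, whose Petersson product converges absolutely and satisfies*
$$\langle E,E'\rangle\sim\pi^{n+1}\,\frac{L^S(d,\sigma\otimes\chi)}{L^S(d+1,\sigma\otimes\chi)}\,\langle F,F\rangle .$$

These results have limits. Theorem B is a regulator formula of the kind Beilinson predicts, but it is not his conjecture in full. We construct no higher Chow cycle, and we do not show that the class lies in the conjectural standard summand of $\mathrm{End}(M_\sigma)(d)$. We do not reach $d\ge\lambda_n$, so forms of weight $2$ are excluded. Whether non-critical multiple L-values of depth at least two, as in [KR], are periods remains open. Theorem A uses Arthur's multiplicity formula [Ar2] and inherits the standing hypotheses of that work. Theorems B and C do not use it.

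Two earlier ideas drive the proof. The first is Harder's construction of "Anderson motives" [Ha], in which one imposes compact support along only part of the boundary and expects a ratio of consecutive L-values as the extension class. Harder treats modular curves and studies $\mathrm{GSp}_4$. Related extensions occur in [Cas, BC]. The second is the single-valued integration of Brown and Dupont [BD]. It lets us compute a regulator from holomorphic forms alone, as a Petersson product. For $n=0$, that product is a version of Zagier's formula for the norm of an Eisenstein series [Za].

## 1 Preliminaries

We fix notation and state the results that we take from the literature.

### 1.1 Siegel modular forms

Let $G_g=\mathrm{Sp}_{2g}$ act on the Siegel half space $\mathbb H_g$, with factor of automorphy $J(\gamma,Z)=\gamma_{21}Z+\gamma_{22}$. Fix $N\ge3$, and let $S$ be its set of prime divisors. Let $\Gamma_g$ be the principal congruence subgroup of level $N$, and put $X_g=\Gamma_g\backslash\mathbb H_g$.

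Let $(\rho_k,R_k)$ be the representation of $\mathrm{GL}_g$ over $\mathbb Q$ of highest weight $k$. Give it a rational inner product with $\rho_k(A)^*=\rho_k(A^*)$. We set $F|\gamma=\rho_k(J(\gamma,Z))^{-1}F(\gamma Z)$ and
$$\langle F,F'\rangle=\int_{X_g}\langle\rho_k(Y)F,F'\rangle\,d\mu_g,\qquad d\mu_g=\det Y^{-g-1}\,dX\,dY .$$

We call a modular form *algebraic* if its Fourier coefficients are algebraic. By the $q$-expansion principle [FC], these are the $\overline{\mathbb Q}$-rational sections of the automorphic bundle $\mathbb E_k$. They form a $\overline{\mathbb Q}$-structure that is stable under $G_g(\mathbb Z)$ and the Hecke operators.

Hence, after replacing $\sigma$ by an isomorphic copy, it contains an algebraic holomorphic form $F\ne0$ of weight $k=(k_1,\dots,k_n)$. We choose $N$ divisible by the level of $F$ and the conductor of $\chi$. We write $\varphi_F$ for the $R_k$-valued adelic lift of $F$.

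### 1.2 Critical values

Let $\alpha_{1,p},\dots,\alpha_{n,p}$ be the Satake parameters of $\sigma_p$. View $\chi$ as an idele class character and put
$$L^S(s,\sigma\otimes\chi)=\prod_{p\notin S}\Big[(1-\chi_p(p)p^{-s})\prod_{i,\pm}(1-\chi_p(p)\alpha_{i,p}^{\pm1}p^{-s})\Big]^{-1}.$$
For tempered $\sigma$ this converges absolutely when $\mathrm{Re}\,s>1$.

**Theorem 1.1.** *Let $\sigma$ be tempered, $2\le r\le\lambda_n$ and $\chi(-1)=(-1)^{r+n}$. Then*
$$L^S(r,\sigma\otimes\chi)\sim\pi^{w+(n+1)r}\langle F,F\rangle .$$

This is known from the doubling method. See [Sh] for scalar weights, [HPSS] for weights of equal parity, and [Li1, Li2] for arbitrary weights.

We indicate how to read off the exponent in the last case. Put $\kappa=r+n$. The Siegel Eisenstein series of genus $2n$ and weight $\kappa\ge n+2$ is holomorphic and algebraic [Sh]. Apply the algebraic differential operator of [Li1, §4] and pull back. The doubling identity then gives $Z_\infty L^S(r,\sigma\otimes\chi)\sim b\,\langle F,F\rangle$, where
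$$b=L^S(\kappa,\chi)\prod_{j=1}^nL^S(2\kappa-2j,\chi^2)\sim\pi^{(2n+1)\kappa-n(n+1)} .$$
The main theorem of [Li2] evaluates the archimedean integral and gives $Z_\infty\sim\pi^{n\kappa-w}$.

### 1.3 Regulators and periods

Let $0\to\mathcal E_0\to\mathcal E\to\mathcal E_1\to0$ be an extension of real mixed Hodge structures. Choose a complex section $s_F$ that preserves the Hodge filtration. The real regulator of the extension is
$$\mathrm{reg}(\mathcal E)=s_F-\bar s_F\ \in\ \mathrm{Hom}(\mathcal E_1,\mathcal E_0)_{\mathbb C}\big/(F^0+\bar F^0).$$
For a linear form $\nu$ we write $\bar\nu(v)=\overline{\nu(\bar v)}$.

**Lemma 1.2.** *Suppose that $\mathcal E_0,\mathcal E_1$ are pure of weights $w$ and $w+2d$, with $d\ge1$ and all Hodge types in $[0,w+d]^2$. Let $\omega\in F^{w+d}\mathcal E$ and $\nu\in F^0\mathcal E^\vee$ have images $\omega_1$ in $\mathcal E_1$ and $\nu_0$ in $\mathcal E_0^\vee$. Then*
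$$\bar\nu_0(\mathrm{reg}(\mathcal E)\,\omega_1)=\bar\nu(\omega).$$
*If $\mathcal E$ comes from a Nori motive over $\overline{\mathbb Q}$ and $\omega,\nu$ are algebraic de Rham classes, this number lies in $\widehat{\mathcal P}$.*

*Proof.* The class $\omega_1$ has type $(w+d,d)$. We have $F^{w+d}\mathcal E_0=0$, and $\bar\nu$ kills $\bar F^1\mathcal E\supset\bar F^d\mathcal E$. So the left side is well defined, $s_F\omega_1=\omega$, and $\bar\nu(\bar s_F\omega_1)=0$. This gives the identity.

For a rational Betti basis $(e_j)$ with dual basis $(e_j^*)$, we have $\bar\nu(\omega)=\sum_j\overline{\nu(e_j)}\,e_j^*(\omega)$. The numbers $\nu(e_j)$ and $e_j^*(\omega)$ are periods of Nori motives, so they lie in $\widehat{\mathcal P}$ [HM]. This ring is stable under complex conjugation. ∎

### 1.4 Local systems and weights

Let $k$ be a weight in genus $g$ with $k_g\ge g+1$. Put $\mu_i=k_i-g-1$, $a_g=\dim X_g$ and
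$$w_k=a_g+|\mu|=\sum(k_i-i).$$
Let $\mathbb V_k$ be the irreducible local system on $X_g$ of highest weight $\mu$, with Hodge weight $|\mu|$. Algebraic correspondences cut it out of the relative cohomology of a power of the universal abelian variety [An]. We use the four operations on Nori motivic sheaves [IM], so all cohomology groups below are Nori motives.

Let $\mathbb T_g$ be the rational spherical Hecke algebra of $G_g$ away from $N$. For a maximal ideal $\mathfrak m$, a subscript $\mathfrak m$ denotes the $\mathfrak m$-primary summand.

**Lemma 1.3.** *Suppose that $\mathfrak m$ is the kernel of a complex character whose Satake parameters at every $p\nmid N$ have absolute values $(1,\dots,1,p^e)$. Then the only possible weights of $H^*(X_g,\mathbb V_k)_{\mathfrak m}$ and $H^*_c(X_g,\mathbb V_k)_{\mathfrak m}$ are $w_k\pm e$.*

*Proof.* Take a large prime $p\equiv1\pmod N$. Frobenius and the Hecke algebra of $\mathrm{GSp}_{2g}(\mathbb Q_p)$ act on these groups and commute. Consider a common generalised eigenspace with parameters $\alpha_0,\dots,\alpha_g$. The action of the centre gives $\alpha_0^2\alpha_1\cdots\alpha_g=p^{w_k}$.

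By the congruence relation ([FC, VII.4]; see also [Lee]), every Frobenius eigenvalue has the form $\alpha_0\prod_{i\in I}\alpha_i$. Over the given character, its absolute value is therefore $p^{(w_k\pm e)/2}$. The weight filtration is rational, so every non-zero graded piece of the $\mathfrak m$-part has an eigenspace over that character. ∎

## 2 Klingen Eisenstein series

This section proves the analytic part of Theorem C. We construct $E$ and $E'$ in Section 2.1 and compute an archimedean integral in Section 2.2. Sections 2.3 and 2.4 treat the behaviour at the boundary and the Petersson product.

From now on we assume (H) and write
$$G=G_{n+1},\quad X=X_{n+1},\quad \ell=d+n+1,\quad k'=(k_1,\dots,k_n,\ell).$$
The weight $k'$ is dominant because $d<\lambda_n$.

### 2.1 Two sections with disjoint support

Write $Z=\begin{pmatrix}Z_1&z\\ z^t&\tau\end{pmatrix}$ with $Z_1\in\mathbb H_n$, and put $\eta(Z)=\det Y/\det Y_1$. Let $P=MU$ be the Klingen parabolic subgroup that stabilises the boundary component $\tau=i\infty$. We write the elements of $M=\mathrm{GL}_1\times G_n$ as $m(t,h)$, normalised so that $m(t,h)$ multiplies $\eta$ by $t^2$. Adelically, $\eta$ is the height function $|t|^2$.

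The elements of $U$ act by
$$u(x,y,b):\ Z\mapsto AZA^t+\begin{pmatrix}0&y\\y^t&b\end{pmatrix},\qquad A=\begin{pmatrix}1&0\\x^t&1\end{pmatrix}.$$
We use the measure $dx\,dy\,db$. Let $w_0$ be the inversion $\begin{pmatrix}0&-1\\1&0\end{pmatrix}$ in the last coordinate. We identify $R_k$ with the subspace of $R_{k'}$ fixed by the matrices $\begin{pmatrix}1_n&*\\0&1\end{pmatrix}$.

Let $K_\infty$ be the stabiliser of $i1_{n+1}$, and let $K(N)\subset G(\widehat{\mathbb Z})$ be the principal congruence subgroup. Define $f_s:G(\mathbb A)\to R_{k'}$ by
$$f_s(u\,m(t,h)\,\kappa_\infty\kappa)=\chi(t)|t|^{s+n+1}\rho_{k'}(J(\kappa_\infty,i))^{-1}\varphi_F(h)$$
for $\kappa_\infty\in K_\infty$ and $\kappa\in w_0U(\widehat{\mathbb Z})K(N)$, and by zero elsewhere. Define $f'_s$ in the same way, with $\bar\chi$ in place of $\chi$ and with $\kappa\in K(N)$.

These functions are well defined because $\chi(-1)=(-1)^\ell$ and $P\cap w_0Uw_0^{-1}=1$. Their supports are disjoint, since they lie in different Bruhat cells modulo any prime in $S$. The coordinates of $f_s$ belong to $\mathrm{Ind}_P^G(\chi|\cdot|^s\otimes\sigma)$ and are spherical outside $S$. At the real place, $f_s$ corresponds to the function $F(Z_1)\eta(Z)^{(s-d)/2}$.

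Let $E(s)$ and $E'(s)$ be the Eisenstein series of $f_s$ and $f'_s$. The constant term of $E(s)$ along $P$ is $f_s+M(s)f_s$, where
$$M(s)f_s(g)=\int_{U(\mathbb A)}f_s(w_0ug)\,du .$$
Its constant terms along the other proper standard parabolic subgroups vanish.

### 2.2 The archimedean intertwining operator

**Lemma 2.1.** *The real intertwining operator sends the real component of $f_s$ to $c(s)$ times that of $f_{-s}$. The function $c$ is holomorphic for $\mathrm{Re}\,s>0$, and*
$$c(d)=0,\qquad c'(d)=\frac{i^{-\ell}\,2^{n-d}\,\pi^{n+1}}{d\prod_{j=1}^n(d+\lambda_j)} .$$

*Proof.* The restriction of $\rho_{k'}$ to $\mathrm U(n)$ contains $\rho_k$ once, and its other constituents have smaller degree. All non-minimal types of $\sigma_\infty$ have larger degree. By Frobenius reciprocity, our $K_\infty$-type therefore has multiplicity one, and the operator acts on it by a scalar $c(s)$. The defining integral converges absolutely and locally uniformly for $\mathrm{Re}\,s>0$, because $\sigma_\infty$ is tempered.

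The scalar depends only on $\sigma_\infty$, so we may compute it with matrix coefficients. This replaces $F(Z_1)$ by $\rho_k((Z_1+i)/2i)^{-1}v$, where $v$ is a unit highest weight vector. We then evaluate at $Z=i$ and pair with $v$.

For $u=u(x,y,b)$, put
$$\xi=y+ix,\qquad \tau=b+i(1+|x|^2),\qquad t=b-x^ty .$$
The point $w_0u\cdot i$ has upper left block $i-\xi\xi^t/\tau$. Its height is $(1+|\xi|^2+t^2)^{-1}$, the inverse square length of the last row of $w_0u$. Hence
$$c(s)=\int(1+|\xi|^2+t^2)^{-(s-d)/2}\,\langle\rho_{k'}(Q)^{-1}v,v\rangle\,d\xi\,dt,$$
where
$$Q=\begin{pmatrix}1-\xi\xi^t/2i\tau&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\\xi^t&\tau\end{pmatrix}\begin{pmatrix}1&-x\\0&1\end{pmatrix}.$$
The matrix $\begin{pmatrix}1&\xi/2i\tau\\0&1\end{pmatrix}$ fixes $v$. Multiplying $Q$ on the left by it, we may take
$$Q=\begin{pmatrix}1&\bar\xi/2i\\\xi^t&t+i\end{pmatrix}.$$

The lower right minors of this matrix are
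$$P_j=t+i\Big(1+\tfrac12\sum_{l>j}|\xi_l|^2\Big),\qquad0\le j\le n .$$
The upper left minors of $Q^{-1}$ are then $P_j/P_0$ for $1\le j\le n$, and $1/P_0$. Thus
$$\langle\rho_{k'}(Q)^{-1}v,v\rangle=q(t):=\prod_{j=0}^nP_j^{e_j},\qquad e_0=-k_1,\quad e_j=k'_j-k'_{j+1}\ \ (j\ge1).$$
The function $q$ is holomorphic in the upper half plane and is $O(|t|^{-\ell})$. So $\int q\,dt=0$, and $c(d)=0$.

For $R>0$ we have
$$\int_{\mathbb R}\log(t^2+R^2)\,q(t)\,dt=-2\pi\int_R^\infty q(i\theta)\,d\theta .$$
Indeed, both sides tend to $0$ as $R\to\infty$, and both have derivative $2\pi q(iR)$. Apply this with $R^2=1+|\xi|^2$, and use the variables $u_j=\theta+1+\frac12\sum_{l>j}|\xi_l|^2$. The condition $\theta>R$ becomes $u_0<u_n^2/2$, so
$$c'(d)=i^{-\ell}2^n\pi^{n+1}\int_{2<u_n<\dots<u_0<u_n^2/2}\ \prod_ju_j^{e_j}\,du_0\cdots du_n .$$

Finally substitute $u_{j-1}=u_je^{b_j}$ for $1\le j\le n$, and $u_n=2e^{b_0+\dots+b_n}$. The domain becomes the positive orthant. The integrand becomes
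$$2^{-d}\exp\Big(-db_0-\sum_{j\ge1}(d+\lambda_j)b_j\Big)\,db_0\cdots db_n ,$$
which gives the stated value. ∎

### 2.3 Holomorphy and vanishing at the boundary

By the Gindikin–Karpelevich formula, the places outside $S$ contribute the factor
$$r(s)=L^S(s,\sigma\otimes\chi)\big/L^S(s+1,\sigma\otimes\chi)$$
to $M(s)$. By (H), it is holomorphic and non-zero at $s=d$. The remaining local operators converge for $\mathrm{Re}\,s>0$, by temperedness. So the Eisenstein series of every finite vector is holomorphic at $s=d$, since its constant terms are [MW, IV.1]. The same holds for $\bar\chi$. Put $E=E(d)$ and $E'=E'(d)$.

The sections $f_d$ and $f'_d$ are killed by the antiholomorphic part of the Lie algebra, and the Eisenstein map is equivariant. Hence $E$ and $E'$ are holomorphic modular forms of weight $k'$ for $\Gamma_{n+1}$.

Since $c(d)=0$, their constant terms are exactly $f_d$ and $f'_d$. Thus, for $\gamma\in G(\mathbb Z)$, the Siegel operator sends $E|\gamma$ and $E'|\gamma$ either to zero or to a root of unity times a $G_n(\mathbb Z)$-translate of $F$.

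Let $X^*$ be the minimal compactification and $\partial=X^*\setminus X$. The boundary components of corank one correspond to primitive vectors modulo $N$, up to sign. Let $\mathcal B$ be the set of components given by unit multiples of the vector whose line is fixed by $P$. Let $\Sigma\subset\partial$ be the closure of their union. Fix a smooth projective toroidal compactification $\overline X\to X^*$ with normal crossing boundary.

**Lemma 2.2.** *As sections of the canonical extension of $\mathbb E_{k'}$ to $\overline X$, the form $E$ vanishes at all points over $\Sigma$, and $E'$ vanishes at all points over $\partial\setminus\Sigma$. The integral $\langle E,E'\rangle$ converges absolutely.*

*Proof.* Consider a point over a component of corank $r$. The value of a form there involves only Fourier coefficients whose index vanishes on the corresponding $r$-dimensional space. For $r\ge2$ these coefficients are zero, because $F$ is cuspidal. For $r=1$ they are the coefficients of the image under the Siegel operator. By the choice of supports, this image is zero for $E$ on $\mathcal B$, and for $E'$ outside $\mathcal B$.

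In local coordinates with boundary $q_1\cdots q_j=0$, the Petersson metric grows at most like a power of the logarithms. The integrand is therefore bounded by $\prod|q_i|^{-1}$ times such a power, which is integrable. ∎

### 2.4 The Petersson product

**Theorem 2.3.** *We have*
$$\langle E,E'\rangle\in\mathbb Q^\times\,i^{\ell}\pi^{n+1}\,r(d)\,\langle F,F\rangle .$$

*Proof.* We use the Maass–Selberg argument. For large $T$, Arthur's truncation of $E(s)$ is
$$\Lambda^TE(s)(g)=E(s)(g)-\sum_{\delta\in P(\mathbb Q)\backslash G(\mathbb Q)}\big((f_s+M(s)f_s)1_{\eta>T}\big)(\delta g).$$
It is rapidly decreasing. Its product with $E'$ is meromorphic in $s$, and holomorphic at $s=d$ [Ar1].

For large $\mathrm{Re}\,s$, the truncation is the sum over $\delta$ of $f_s1_{\eta\le T}-M(s)f_s1_{\eta>T}$. Unfold this sum against $E'$, whose constant term is $f'_d$. The first term contributes nothing, because $f_s$ and $f'_d$ have disjoint supports.

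For the second term we need $M(s)f_s$ only on the support of $f'_d$. At a prime $p\in S$, the element $w_0u$ lies in the support of $f_s$ exactly when $u\in U(\mathbb Z_p)$. Therefore
$$M(s)f_s(h\kappa)=c(s)\,r(s)\,\varphi_F(h)\qquad(h\in G_n(\mathbb A),\ \kappa\in K(N)).$$
In the coordinates $Z=u\cdot\mathrm{diag}(Z_1,i\eta)$ we have $d\mu_{n+1}=\eta^{-n-1}\,du\,d\mu_n\,d\eta/\eta$. The Petersson metric on $R_k\subset R_{k'}$ carries the extra factor $\eta^\ell$. So, with a positive rational constant $C$ that comes from indices of subgroups,
$$\langle\Lambda^TE(s),E'\rangle=-C\,c(s)r(s)\langle F,F\rangle\int_T^\infty\eta^{(d-s)/2}\frac{d\eta}\eta=-2C\,\frac{c(s)}{s-d}\,r(s)\,T^{(d-s)/2}\langle F,F\rangle .$$
Continuing to $s=d$, we get $\langle\Lambda^TE,E'\rangle=-2C\,c'(d)\,r(d)\langle F,F\rangle$.

It remains to remove the truncation. The difference $E-\Lambda^TE$ is the sum over $\delta$ of $f_d1_{\eta>T}$. Its product with $E'$ unfolds to the integral of $\langle f_d,E'\rangle$ over the part $\eta>T$ of $P(\mathbb Q)\backslash G(\mathbb A)$.

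On the support of $f_d$, the constant term of $E'$ vanishes. Integration by parts along $U$, as in [MW, I.2.10], then bounds $E'$ at $u\,m(t,h)\kappa$ by $O(|t|^{-A}\|h\|^{B})$ for $|t|\ge1$. Here $A$ is arbitrary and $B$ depends on $A$. Since $\varphi_F$ decreases rapidly, the unfolded integral converges absolutely. It is zero, as one sees by integrating first over $U(\mathbb Q)\backslash U(\mathbb A)$.

Hence $\langle E,E'\rangle=\langle\Lambda^TE,E'\rangle$, and Lemma 2.1 completes the proof. ∎

## 3 The mixed motive

Here we construct $\mathcal E$. Section 3.1 determines the relevant part of the boundary cohomology. Section 3.2 builds the extension, and Section 3.3 deduces that $E$ and $E'$ are algebraic.

Write $\mathbb V=\mathbb V_{k'}$, $a=\dim X$ and $m=w_{k'}=w+d$. Let $\mathfrak m\subset\mathbb T_{n+1}$ and $\mathfrak m_\sigma\subset\mathbb T_n$ be the annihilators of $E$ and $F$. The Satake parameters of $E$ are $(\alpha_{1,p},\dots,\alpha_{n,p},\chi_p(p)p^{-d})$. Up to inversion, their absolute values are $(1,\dots,1,p^d)$. We put
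$$M_\sigma=H^{a_n}(X_n,\mathbb V_k)_{\mathfrak m_\sigma}.$$

### 3.1 Boundary cohomology

Let $\mathcal G$ be the restriction to the boundary of the derived direct image of $\mathbb V$ on the minimal compactification. On a component of corank $r$, its cohomology sheaves come from $H^*(\Gamma',H^*(\mathfrak u,\mathbb V))$. Here $\mathfrak u$ is the nilradical of the corresponding maximal parabolic subalgebra, and $\Gamma'\subset\mathrm{GL}_r(\mathbb Z)$ is a congruence subgroup. This description holds in the étale realisation [Pi] and in the Hodge realisation [BW]. The Hecke algebra acts through the constant term map to the Levi subgroup $\mathrm{GL}_r\times G_{g-r}$.

**Lemma 3.1.** *In any genus $g$ and for any $\mathbb V_k$, consider a system of Hecke eigenvalues in the compactly supported cohomology of the corank $r$ stratum with coefficients in $\mathcal G$. At every $p\nmid N$, at least $r$ of its $g$ Satake parameters have absolute value different from $1$.*

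*Proof.* By Kostant's theorem, each constituent of $H^*(\mathfrak u,\mathbb V_k)$ gives the factor $\mathrm{GL}_r$ a normalised infinitesimal character of the following kind: its entries are $r$ of the numbers $k_i-i$, with signs. These are non-zero integers with distinct absolute values.

By Franke's theorem [Fr], the $r$ Satake parameters that come from $\mathrm{GL}_r$ are those of a collection of cuspidal representations $\pi_j$ of general linear groups. The infinitesimal characters of the $\pi_j$ partition these $r$ entries.

By Clozel's purity lemma [Cl, Lemme 4.9], the infinitesimal character of $\pi_j$ is symmetric about some $c_j/2$ with $c_j\in\mathbb Z$. Moreover $\pi_j$ is the twist of a unitary representation by $|\det|^{c_j/2}$. We have $c_j\ne0$, because no entry is zero and no two entries are opposite.

The Satake parameters of a unitary cuspidal representation have absolute values strictly between $p^{-1/2}$ and $p^{1/2}$ [JS]. So none of the $r$ parameters has absolute value $1$. ∎

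**Proposition 3.2.** *The motive $M_\sigma$ is pure of weight $w$. Only components of corank one contribute to $H^*(\partial,\mathcal G)_{\mathfrak m}$. In the Hodge and étale realisations, $H^{a-1}(\partial,\mathcal G)_{\mathfrak m}$ is a summand of a sum of copies of $M_\sigma$, and $H^a(\partial,\mathcal G)_{\mathfrak m}$ is a summand of a sum of copies of $M_\sigma(-d)$.*

*Proof.* Apply Lemma 3.1 in genus $n$. The ideal $\mathfrak m_\sigma$ does not occur on the boundary, so
$$H^q_c(X_n,\mathbb V_k)_{\mathfrak m_\sigma}=H^q(X_n,\mathbb V_k)_{\mathfrak m_\sigma}.$$
This group is therefore pure of weight $w+q-a_n$. By Lemma 1.3 with $e=0$, it vanishes unless $q=a_n$.

In genus $n+1$, Lemma 3.1 excludes all strata of corank at least two. A component of corank one is a copy of $X_n$. On it, the sheaves $H^j(\mathfrak u,\mathbb V)$ for $0\le j\le2n+1$ give $\mathrm{GL}_1$ the exponents
$$\lambda_1,\dots,\lambda_n,\ d,\ -d,\ -\lambda_n,\dots,-\lambda_1,$$
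in this order and up to a common sign.

Now compare absolute values of Satake parameters. Only $j=n$ and $j=n+1$ can contribute to the $\mathfrak m$-part, and only through the $\mathfrak m_\sigma$-part of the cohomology of $X_n$. For these two degrees, Kostant's theorem gives the sheaves $\mathbb V_k$ and $\mathbb V_k(-d)$. Since $a=a_n+n+1$, they contribute in total degrees $a-1$ and $a$. ∎

### 3.2 Construction of the extension

Consider the open immersions
$$X\xrightarrow{\ j\ }X^*\setminus\Sigma\xrightarrow{\ \iota\ }X^*$$
and define
$$H=H^a(X^*,\iota_!Rj_*\mathbb V).$$

A Hecke correspondence away from $N$ multiplies the class modulo $N$ of a primitive vector by a unit. It therefore preserves $\mathcal B$ and its complement. It extends to a pair of finite maps of minimal compactifications, under which $\Sigma$ has the same preimage. So $\mathbb T_{n+1}$ acts on the Nori motive $H$, and we can set
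$$\mathcal E=H_{\mathfrak m}.$$

**Theorem 3.3.** *There is an exact sequence $0\to\mathcal E_0\to\mathcal E\to\mathcal E_1\to0$ whose outer terms are pure of weights $w$ and $w+2d$. In the Hodge and étale realisations, they are subquotients of sums of copies of $M_\sigma$ and $M_\sigma(-d)$, respectively.*

*Proof.* The weights of $H^a_c(X,\mathbb V)$ are at most $m$, and those of $H^a(X,\mathbb V)$ are at least $m$. By Lemma 1.3, their $\mathfrak m$-parts are pure of weights $m-d$ and $m+d$. Hence
$$H^a_c(X,\mathbb V)_{\mathfrak m}\longrightarrow H^a(X,\mathbb V)_{\mathfrak m}\quad\text{is zero.}\tag{3.1}$$
It follows that $H^a_c(X,\mathbb V)_{\mathfrak m}$ is a quotient of $H^{a-1}(\partial,\mathcal G)_{\mathfrak m}$.

Now use the exact sequence
$$H^a_c(X,\mathbb V)_{\mathfrak m}\to\mathcal E\to H^a_c(\partial\setminus\Sigma,\mathcal G)_{\mathfrak m}.$$
Only components of corank one contribute to the last term, so it is a summand of $H^a(\partial,\mathcal G)_{\mathfrak m}$. Let $\mathcal E_0$ be the image of the first map and $\mathcal E_1$ the image of the second. Proposition 3.2 gives the claim. ∎

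### 3.3 Algebraicity of the Eisenstein series

The next argument goes back to Harris [Hs].

**Proposition 3.4.** *The forms $E$ and $E'$ are algebraic.*

*Proof.* A non-zero cusp form of weight $k'$ gives a class in the image of $H^a_c(X,\mathbb V)\to H^a(X,\mathbb V)$. This class is non-zero, because it pairs with its conjugate to a non-zero multiple of the Petersson norm. By (3.1), the $\mathfrak m$-part of the space of modular forms of weight $k'$ contains no non-zero cusp form.

So the Siegel operators at all components of corank one are jointly injective on that $\mathfrak m$-part. The $\mathfrak m$-part and these operators are defined over $\overline{\mathbb Q}$. The images of $E$ are algebraic by Section 2.3, so $E$ is algebraic. The same argument, with $\bar\chi$ in place of $\chi$, applies to $E'$. ∎

Together with Lemma 2.2 and Theorem 2.3, this proves Theorem C.

## 4 Regulators and periods

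We now join the two preceding sections. Section 4.1 turns the Eisenstein series into de Rham classes, Section 4.2 proves the regulator formula, and Section 4.3 applies it to symmetric powers.

### 4.1 Logarithmic forms

Put $\mu_i=k'_i-n-2$. Let $\mathcal K\to X$ be a fibre power of the universal abelian variety with more than $\mu_1$ factors. By [FC, VI.1.1], for a suitable choice of $\overline X$ it has a smooth compactification $\overline{\mathcal K}\to\overline X$ on which the relative logarithmic $1$-forms are the pullback of a sum of copies of the Hodge bundle.

We have $\mathbb E_{k'}=\Omega^a_{\overline X}(\log)\otimes\mathbb E_\mu$. This gives a map of vector bundles over $\overline{\mathbb Q}$, from the pullback of $\mathbb E_{k'}$ to $\Omega^m_{\overline{\mathcal K}}(\log D)$, where $D$ is the boundary. After further blow-ups in the boundary, we may assume the following:

- $\overline{\mathcal K}$ is projective and $D$ has simple normal crossings;
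- the preimage of $\Sigma$ is a union $D_0$ of components of $D$.

Let $D_1$ be the union of the remaining components. By Lemma 2.2 and Proposition 3.4, the forms $E$ and $E'$ give algebraic sections
$$\omega_E\in H^0\big(\Omega^m(\log D)(-D_0)\big),\qquad\omega_{E'}\in H^0\big(\Omega^m(\log D)(-D_1)\big).$$
They are closed, as are all global logarithmic forms.

The complex $\Omega^\bullet(\log D)(-D_0)$ computes the relative cohomology
$$H^m(\overline{\mathcal K}\setminus D_1,\,D_0\setminus D_1)\tag{4.1}$$
with its Hodge filtration and its algebraic de Rham structure. So $\omega_E$ defines an algebraic class $\omega$ in $F^m$ of (4.1).

By proper base change along $\overline{\mathcal K}\to X^*$, the motive $H$ is a direct summand of (4.1). The class $\omega$ lies in this summand. Indeed, the isogenies of $\mathcal K$ place it in the part that belongs to the Schur functor $S_\mu$ of the relative $H^1$. The constituents of that Schur functor other than $\mathbb V$ are twists $\mathbb V'(-j)$, with $j\ge1$, of local systems that occur in degree $|\mu|-2j$. They contribute nothing to $F^m$.

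The construction of $\omega$ commutes with pullback to smaller level and with conjugation, and hence with Hecke operators. Therefore $\omega\in F^m\mathcal E$.

Choose a line bundle on $\overline{\mathcal K}$ that restricts to a multiple of the product polarisation on the fibres. Let $\theta$ be a smooth real form representing its rational first Chern class, and put $e=\dim\mathcal K-m$. The class of $\omega_{E'}$ lies in the analogue of (4.1) with $D_0$ and $D_1$ exchanged. Cup product therefore defines a linear form on (4.1):
$$\nu(v)=(2\pi i)^{-m}\int v\cup[\omega_{E'}]\cup\theta^e .$$
It is algebraic in the de Rham realisation, and it kills $F^1$. We restrict it to $\mathcal E$.

**Proposition 4.1.** *We have $\bar\nu(\omega)\sim\pi^m\langle E,E'\rangle$.*

*Proof.* We first show that the cup product is computed by the obvious integral. For forms of top degree, this is the formula of [BD].

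Let $\alpha$ and $\beta$ be local sections of $\Omega^\bullet(\log D)(-D_0)$ and $\Omega^\bullet(\log D)(-D_1)$. Along each component $q=0$ of $D$, one of them vanishes as a logarithmic form. So $\alpha\wedge\bar\beta$ is locally integrable. Moreover, its integrals over the tubes $|q|=\varepsilon$ tend to zero, so no residue occurs in Stokes' formula.

Thus $\alpha\otimes\bar\beta\mapsto\alpha\wedge\bar\beta$ is a morphism of complexes from the tensor product to the complex of currents. The source is quasi-isomorphic to the extension by zero of $\mathbb C_{\mathcal K}$. A morphism out of such a sheaf in the derived category is determined by its restriction to $\mathcal K$. Our morphism is therefore the cup product, and
$$\bar\nu(\omega)=\pm(2\pi i)^{-m}\int_{\mathcal K}\omega_E\wedge\overline{\omega_{E'}}\wedge\theta^e .$$

Now integrate along the fibres. The forms $\omega_E$ and $\omega_{E'}$ have full degree on the base, so only the class of $\theta$ on each fibre matters. We may use the invariant representative, which on each factor is a rational multiple of $i\sum(Y^{-1})_{jl}\,dz_j\wedge d\bar z_l$. On holomorphic forms of degree $|\mu|$, the resulting pairing is a non-zero algebraic multiple of the one induced by $Y$.

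The algebraic trivialisations used in Fourier expansions are $2\pi i\,dz_j$ and $2\pi i\,dZ_{jl}$. So each of the two forms carries a factor $(2\pi i)^m$. The integral is therefore $\sim\pi^{2m}\langle E,E'\rangle$. ∎

### 4.2 The regulator formula

**Theorem 4.2.** *Let $\omega_1$ and $\nu_0$ be the images of $\omega$ and $\nu$ in $\mathcal E_1$ and $\mathcal E_0^\vee$. Then*
$$\bar\nu_0\big(\mathrm{reg}(\mathcal E)\,\omega_1\big)\sim\pi^{w+d}\langle E,E'\rangle\sim\pi^{-nd}L^S(d,\sigma\otimes\chi).$$
*This number is non-zero and lies in $\widehat{\mathcal P}$.*

*Proof.* The Hodge types of (4.1) lie in $[0,m]^2$. By Theorem 3.3, Lemma 1.2 applies to $\mathcal E$. Together with Proposition 4.1, it gives the first relation and the membership in $\widehat{\mathcal P}$.

Theorem 1.1 applies with $r=d+1$. Combining it with Theorem 2.3, we find
$$\langle E,E'\rangle\sim\pi^{\,n+1-w-(n+1)(d+1)}L^S(d,\sigma\otimes\chi)=\pi^{-w-(n+1)d}L^S(d,\sigma\otimes\chi).$$
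This is the second relation. The value is non-zero by the Euler product if $d\ge2$, and by (H) if $d=1$. ∎

This completes the proof of Theorem B.

### 4.3 Symmetric powers

**Theorem 4.3.** *Let $n\ge1$, and let $\Pi$ be a self-dual, regular algebraic, cuspidal automorphic representation of $\mathrm{GL}_{2n+1}(\mathbb A)$ with trivial central character. Write its infinitesimal character as $(\lambda_1>\dots>\lambda_n>0>-\lambda_n>\dots>-\lambda_1)$. If $1\le d<\lambda_n$ and $\chi(-1)=(-1)^{d+n+1}$, then the finite part $L(d,\Pi\otimes\chi)$ lies in $\widehat{\mathcal P}$.*

*Proof.* The representation $\Pi$ is a simple generic parameter for $\mathrm{Sp}_{2n}$, so its global component group is trivial. By [Ar2, Theorem 1.5.2], every member of its global packet occurs in the discrete spectrum.

The packet at infinity consists of the discrete series with infinitesimal character $\lambda$. Choose $\sigma$ in the global packet with $\sigma_\infty$ holomorphic. It is cuspidal, because $\sigma_\infty$ is tempered [Wa].

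Every $\Pi_p$ is tempered, by base change to a CM field and [Ca]. Hence every $\sigma_p$ is tempered. The function $L^S(s,\sigma\otimes\chi)=L^S(s,\Pi\otimes\chi)$ is holomorphic and non-zero at $s=1$ [JS]. So (H) holds, and Theorem 4.2 applies.

The omitted Euler factors are finite and non-zero at $d$, by temperedness. They are algebraic because the finite part of $\Pi$ is defined over a number field [Cl]. ∎

*Proof of Theorem A.* Let $\pi_f$ be the unitary representation attached to $f$, with central character $\varepsilon$. By Newton and Thorne [NT], $\Pi=\mathrm{Sym}^{2n}\pi_f\otimes\varepsilon^{-n}$ is cuspidal automorphic. It satisfies the hypotheses of Theorem 4.3, with $\lambda_i=(n+1-i)(k-1)$.

Put $d=j-n(k-1)$ and $\chi=\psi\varepsilon^n$. Then $L(\mathrm{Sym}^{2n}f\otimes\psi,j)=L(d,\Pi\otimes\chi)$ and $1\le d<k-1=\lambda_n$. Since $\varepsilon(-1)=(-1)^k$, we have
$$\chi(-1)=(-1)^{j+1+nk}=(-1)^{d+n+1}.$$
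So Theorem 4.3 applies. ∎

**Remark 4.4.** For $f=\Delta$ and every $n\ge1$, Theorem A covers the five odd integers $j$ with $11n<j<11n+11$. The example in the introduction is the case $n=2$, $d=1$, $w=33$.
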